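\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm,heightrounded=true,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lip}{Lip}
\DeclareMathOperator{\rank}{rank}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\II}{{\rm II}}

\begin{document}

\title{The Horowitz-Myers inequality and its rigidity in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


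\begin{abstract}
\noindent Horowitz and Myers conjectured that, among metrics with scalar curvature $R\ge -n(n-1)$ and a given flat torus at conformal infinity, the mass is least on a static slice of an AdS soliton. Brendle and Hung proved this, with a rigidity statement, when $3\le n\le 7$ and $n-2$ of the circle coordinates at infinity extend over the manifold. We prove the inequality and its rigidity in every dimension $n\ge 3$. We need only that the loops at infinity which contract in the bulk form a lattice of rank at most two. Horizons are allowed, orientability is not required, and for the inequality there may be arbitrary further ends. The inequality comes from a dimension descent in which the singularities of minimal hypersurfaces are hidden behind an explicit shielding function. Rigidity comes from varying the flat metric at infinity, which forces a minimizer to carry $n-2$ Killing fields. The conjecture remains open when the lattice of contractible loops has rank three or more.
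\end{abstract}

\maketitle

\section{Introduction}

\noindent When the conformal infinity of an asymptotically hyperbolic manifold is a sphere, the state of least mass is hyperbolic space. Horowitz and Myers \cite{HM} found that a torus behaves differently. One of its circles can close off in the interior, and the resulting static spacetime, the \emph{AdS soliton}, has negative mass. The AdS/CFT correspondence matches this mass with the Casimir energy of a field theory on the torus, and so predicts that the soliton is the ground state. Following Woolgar \cite{Woolgar}, we call its time-symmetric slices \emph{Horowitz-Myers geons}, and we state the prediction as follows.

\begin{conjecture}[Riemannian Horowitz-Myers conjecture; \cite{HM, CM, Woolgar}]\label{conj}
Let $(M,g)$ be a complete asymptotically Poincar\'e-Einstein manifold of dimension $n\ge 3$, whose conformal infinity is a flat torus $(T,h_0)$ and whose boundary is empty or compact and totally geodesic. If $R\ge -n(n-1)$, then the Wang mass obeys
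\[
m\ge m_0:=-\left(\frac{4\pi}{n\ell_0}\right)^n|T|\ ,
\]
where $|T|$ is the volume of $T$ and $\ell_0$ is the length of its shortest closed geodesic.
\end{conjecture}

Woolgar \cite{Woolgar} assumed the conjecture and deduced that a metric of mass $m_0$ is static. For $n=3$, under a condition on the lapse, he identified it as a geon. In higher dimensions the argument stopped for want of a static uniqueness theorem. Barzegar, Chru\'sciel, H\"orzinger, Maliborski, and Nguyen \cite{BCHMN} verified the conjecture for multiply warped products. The decisive advance is due to Brendle and Hung \cite{BH1}. They proved the inequality for $3\le n\le 7$, on orientable manifolds with one end and no boundary, provided that the projection $T=S^1\times T^{n-2}\to T^{n-2}$ extends over $M$. In \cite{BH2} they showed, in the same setting and for rectangular tori, that equality forces $g$ to be locally isometric to a geon. These are the strongest results known to us. For nonnegativity of the mass when no circle closes off, see \cite{CGNP, HJ, GT}.

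We remove the restriction on dimension and weaken the topological hypothesis. Write $T=\R^{n-1}/\Lambda$, let $\cE$ be the end of $M$ whose conformal infinity is $T$, and set
\begin{equation}\label{defK}
K:=\ker\big(\Lambda=\pi_1(\cE)\to\pi_1(M)\big)\ ,\qquad \ell:=\inf\{|\gamma|_{h_0}: 0\ne\gamma\in K\}\ .
\end{equation}
Thus $\ell$ is the length of the shortest essential loop at infinity which contracts in the bulk, and $\ell=\infty$ if $K=0$.

\begin{theorem}[Mass inequality and rigidity]\label{main}
Let $(M,g)$ be a complete connected manifold of dimension $n\ge 3$ with a toroidal end $\cE$ (Definition \ref{defend}) and with $R\ge -n(n-1)$. Let $\partial M$ be compact, possibly empty, with mean curvature $H\le n-1$ for the normal pointing into $M$. Assume that $\rank K\le 2$.
\begin{enumerate}
\item[(i)] The mass of $\cE$ obeys
\begin{equation}\label{ineq}
m\ge -\left(\frac{4\pi}{n\ell}\right)^n|T|\ .
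\end{equation}
\item[(ii)] Suppose also that $M\setminus\cE$ has compact closure and that $H<n-1$ on $\partial M$. Then equality holds in \eqref{ineq} if and only if $(M,g)$ is isometric to a Horowitz-Myers geon.
\end{enumerate}
\end{theorem}

Since $\ell\ge\ell_0$ and $\rank K\le n-1$, we obtain the following.

\begin{corollary}
Conjecture \ref{conj} holds in every dimension whenever $\rank K\le 2$, and then $m=m_0$ only for a geon of least mass. For $n=3$ there is no topological hypothesis.
\end{corollary}

The hypothesis of \cite{BH1, BH2} implies $\rank K\le 1$. Ours also admits, for example, the manifold obtained from a geon with $n\ge4$ by surgery along one circle factor of its central torus. It admits every $M$ in which $T$ is $\pi_1$-injective, and there it gives $m\ge 0$. Our asymptotics are those of \cite{Woolgar}. They allow a tracefree term one order above the mass, which is absent in \cite{BH1, BH2}, but they ask for more differentiability at infinity than \cite{BH1} does. We do not prove Conjecture \ref{conj} when $\rank K\ge 3$.

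The proof of (i) follows the plan of \cite{BH1}: we descend through weighted minimal hypersurfaces, in the manner of Schoen and Yau \cite{SY}, to a surface, where we use a version of the Brendle-Hung monotonicity formula. For $n\ge8$ the hypersurfaces may be singular. This difficulty was recently overcome for the positive mass theorem by blowing up the metric at the singular set \cite{BHHSZ, BW} (see also \cite{BZ}), together with the shielding principle of Lesourd, Unger, and Yau \cite{LUY}. The scheme of \cite{BW} weakens a coefficient in the weighted curvature inequality which here has to stay sharp. Bi \cite{Bi}, adapting ideas from \cite{OAI}, keeps that coefficient in Gromov's cube inequality by blowing up a prescribed mean curvature instead, with the help of Hardy inequalities. We too blow up a potential rather than the metric. Our potential is written down directly from a Hausdorff cover of the singular set. This is possible because we ask for the sharp inequality only where the gradient of the weight is bounded.

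The proof of (ii) differs from that in \cite{BH2} and uses minimal hypersurfaces only through (i). As in \cite{Woolgar, HJ}, a minimizer is static. But it is also a minimizer when the flat metric at infinity is allowed to vary. This extra information makes the boundary term vanish in a Reilly-type identity, and takes the place of a static uniqueness theorem.

Section 2 contains background. In Sections 3.1--3.3 we set up and carry out the descent, and in Sections 3.4 and 3.5 we deduce (i). Section 4 proves (ii). Section 5 describes what remains open. The Appendix contains the proof of a linear estimate stated in Section 2.

\section{Background}

\subsection{Toroidal ends and the Wang mass}

Fix $\delta\in(0,1)$. A tensor on $(0,x_0]\times T$ is $\cO(x^s)$ if its components, and all their derivatives with respect to $x\partial_x$ and the coordinates of $T$, are bounded by multiples of $x^s$.

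\begin{definition}\label{defend}
A \emph{toroidal end} of $(M,g)$ is a closed subset $\cE\cong(0,x_0]\times T$ on which $g=x^{-2}\bar g$, where $\bar g=dx^2\oplus h_x$, $h_0$ is flat, and
\begin{equation}\label{exp}
h_x=h_0+\frac{x^{n-1}}{n-1}\theta+\frac{x^n}{n}\kappa+\cO(x^{n+\delta})\ ,\qquad \tr_{h_0}\theta=0\ .
\end{equation}
Its \emph{mass aspect} is $\mu:=\tr_{h_0}\kappa$ and its \emph{mass} is $m:=\int_T\mu\, dV(h_0)$.
\end{definition}

Asymptotically Poincar\'e-Einstein metrics with flat conformal infinity have this expansion \cite[Lemma 2.2]{Woolgar}, and $m$ is the mass of \cite{Wang, CH} in the normalization of \cite{Woolgar}. With primes denoting $\partial_x$, the scalar curvature of $\bar g$ is
\begin{equation}\label{Rbar}
\bar R=R_{h_x}-\tr_{h_x} h_x''+\tfrac34|h_x'|^2-\tfrac14(\tr_{h_x} h_x')^2=-(n-1)\mu x^{n-2}+\cO(x^{n-2+\delta})\ .
\end{equation}
For $\varphi>0$, the scalar curvature of $\varphi^{-2}\bar g$ is
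\begin{equation}\label{conf}
\varphi^2\bar R+2(n-1)\varphi\bar\Delta\varphi-n(n-1)|d\varphi|_{\bar g}^2\ .
\end{equation}
Taking $\varphi=x$, we find that $A:=R+n(n-1)=\cO(x^{n+\delta})$. The level sets of $x$ have unit normal $\nu=-x\partial_x$ and second fundamental form
\begin{equation}\label{II}
\II=x^{-2}h_x-\frac{1}{2x}h_x'\ .
\end{equation}

\subsection{Horowitz-Myers geons}

On $\R^2\times\R^{n-2}$, with polar coordinates $\rho\ge0$ and $\xi\in\R/\frac{4\pi}{n}\Z$ on the first factor, consider
\begin{equation}\label{geon}
d\rho^2+\left(\cosh\frac{n\rho}{2}\right)^{4/n}\left[\left(\tanh\frac{n\rho}{2}\right)^2d\xi^2+|dy|^2\right]\ .
\end{equation}
This metric is smooth and has $R=-n(n-1)$. Given a primitive $\gamma\in\Lambda$, rescale $h_0$ so that $|\gamma|=4\pi/n$ and choose Euclidean coordinates $(\xi,y)$ on $\R^{n-1}$ with $\gamma$ along the $\xi$-axis. Then $\Lambda/\Z\gamma$ acts freely and isometrically on \eqref{geon}. The quotient is the \emph{geon} determined by $\gamma$, and it has $K=\Z\gamma$. With $x=4^{1/n}e^{-\rho}$ one finds $\mu=-1$ \cite[Section 2.4]{Woolgar}. Replacing $(h_0,x)$ by $(c^2h_0,cx)$ multiplies $\mu$ by $c^{-n}$, so every geon gives equality in \eqref{ineq}.

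\subsection{The lapse}

On $\partial M$, let $\nu$ be the unit normal pointing into $M$. The next lemma is standard, and a proof is given in the Appendix.

\begin{lemma}\label{linear}
Let $M\setminus\cE$ have compact closure, let $b\in C^\infty(\partial M)$, and let $f\in C^\infty(M)$ be $\cO(x^s)$. If $1<s<n$ or $s=n+\delta$, there is a unique $u$ tending to zero at infinity with
\begin{equation}\label{bvp}
(n-\Delta)u=f\ ,\qquad (u-\partial_\nu u)|_{\partial M}=b\ .
\end{equation}
In the first case $u=\cO(x^s)$. In the second, $u=u_0x^n+\cO(x^{n+\delta})$ with $u_0\in C^\infty(T)$.
\end{lemma}

By \eqref{exp}, $(n-\Delta)\big(x^{-1}-\frac{\mu}{2n}x^{n-1}\big)=\cO(x^{n-1+\delta})$. The lemma therefore provides a \emph{lapse} $N$ with
\begin{equation}\label{lapse}
\Delta N=nN\ ,\qquad (N-\partial_\nu N)|_{\partial M}=0\ ,\qquad N=\frac1x\left(1-\frac{\mu}{2n}x^n+\cO(x^{n+\delta})\right)\ .
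\end{equation}
It is positive by the maximum principle and Hopf's lemma. When $s=n+\delta$, Green's formula gives
\begin{equation}\label{green}
(n+1)\int_Tu_0=\int_MNf+\int_{\partial M}Nb\ .
\end{equation}

\subsection{Weighted minimal hypersurfaces and parallel curves}

For a metric $g$ and a function $\psi$, set
\[
S(g,\psi):=R_g-2\Delta\psi-|\nabla\psi|^2\ .
\]
The weighted area $\int e^\psi$ of a hypersurface in a $k$-manifold is its area for the metric $e^{2\psi/(k-1)}g$. We use three known facts.

\smallskip
\noindent(F1) Area-minimizing integral currents of codimension one with locally bounded mass subconverge to an area-minimizing current. Away from its boundary, such a current is smooth outside a closed set of Hausdorff dimension at most $k-8$, which is empty if $k\le7$. If varifolds with bounded mean curvature converge to a smooth hypersurface of multiplicity one, they do so as $C^{1,\alpha}$ graphs (Allard's theorem). See \cite{Simon, Federer}.

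\smallskip
\noindent(F2) Let $\Sigma$ be a connected, noncompact, two-sided hypersurface which is stationary and stable for weighted area under compactly supported variations. Write $\Delta_\psi:=\Delta_\Sigma+\langle\nabla^\Sigma\psi,\nabla^\Sigma\,\cdot\,\rangle$. Then there is a function $v>0$ with
\begin{equation}\label{jacobi}
\Delta_\psi v+\big(|\II|^2+\ric(\nu,\nu)-\hess\psi(\nu,\nu)\big)v=0\ .
\end{equation}
It is obtained as in \cite{FCS} by solving Dirichlet problems on an exhaustion and using the Harnack inequality, so completeness is not needed. Since $H=-\partial_\nu\psi$, the Gauss equation gives
\begin{equation}\label{gauss}
S(g|_\Sigma,\psi+\log v)=S(g,\psi)+|\II|^2+|\nabla^\Sigma\log v|^2\ .
\end{equation}

\smallskip
\noindent(F3) Let $\Omega$ be a complete connected orientable surface whose boundary is one circle $C$, with geodesic curvature $k_C$ for the outward normal. Let $\varrho$ be the distance from $C$, and $L(s)$ the length of $\{\varrho=s\}$. For almost every $s\in(0,\sup\varrho)$, the set $\Omega_s=\{\varrho\le s\}$ is a domain with piecewise smooth boundary, and in the sense of distributions
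\begin{equation}\label{fiala}
L'(s)\le-\int_Ck_C-\int_{\Omega_s}\tfrac12R\ .
\end{equation}
This is the Fiala-Hartman inequality \cite[Chapter 4]{SST}, \cite[Section 2]{BH1}. We have dropped the Euler characteristic of $\Omega_s$, which is nonpositive because $\Omega_s$ is connected and its boundary is not.

\section{Dimension descent and the mass inequality}

\subsection{Shielded manifolds}

Fix $n\ge3$, the torus $(T,h_0)$, and constants $\eta,\lambda>0$. For a locally Lipschitz function $\Phi$, let $\lip\Phi(p)$ be the limit of its Lipschitz constants on small balls about $p$.

\begin{definition}\label{datum}
Let $2\le k\le n$. A \emph{$k$-datum} consists of a complete connected $k$-manifold $(X,g)$ without boundary, smooth functions $\psi:X\to\R$ and $\chi:X\to[0,1]$, a continuous function $\Phi:X\to[0,\infty]$ which is locally Lipschitz where finite, and a smooth map $\Pi:\{\chi<1\}\to T$, subject to the following conditions.
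\begin{enumerate}
\item[(D1)] $X$ has an end $E=[t_0,\infty)\times T'$, where $t_0>0$ and $(T',h')$ is a flat $(k-1)$-torus. On $E$ we have $g=dt^2\oplus h'$, $\chi=\Phi=0$, and $\psi=a\log t+{\rm const}$ with $0<a<1$.
\item[(D2)] $\Pi_*:\pi_1(E)\to\Lambda$ is injective, and $|d\Pi|\le\lambda$ on $\{0<\chi<1\}\cap\{\Phi<\infty\}$.
\item[(D3)] There is a positive continuous function $\varsigma$ on $X$ such that, on $\{\Phi<\infty\}$ and for all vectors $Y$ with $|Y|\le\chi$,
\begin{equation}\label{Q}
\begin{split}
\cQ:=\ &S(g,\psi)-2\langle Y,\nabla\psi\rangle+(n-k)|Y|^2+n(n-1)\chi^2-2(n-1+\eta)|\nabla\chi|\\
&+2n\chi\Phi+\Phi^2-2\lip\Phi\ \ge\ \varsigma\ .
\end{split}
\end{equation}
\end{enumerate}
We write $K(X)\subset\Lambda$ for the image under $\Pi_*$ of the kernel of $\pi_1(E)\to\pi_1(X)$.
\end{definition}

The region $\chi=1$ is the bulk. Negative mass will be stored as the surplus $\eta$ of curvature in the layer $0<\chi<1$. The function $\Phi$ is a shield, and nothing is asked of the curvature where it is infinite. If $Y$ were unrestricted and $k<n$, minimizing over $Y$ would produce the term $-|\nabla\psi|^2/(n-k)$ of \cite{BH1}. The restriction $|Y|\le\chi$ leaves room to deal with singularities. The object of Sections 3.1--3.3 is to prove the following.

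\begin{proposition}\label{short}
If $X$ is a $k$-datum with $\rank K(X)\le2$, then $K(X)$ contains a vector $\gamma\neq0$ with
\begin{equation}\label{length}
|\gamma|\le\frac{4\pi}{n}\,\lambda\,(2\eta)^{-1/n}\ .
\end{equation}
\end{proposition}

We shall use the following observation twice:
\begin{equation}\label{add}
\text{adding a function $\Psi\ge0$ to $\Phi$ lowers $\cQ$ by at most $2\lip\Psi-\Psi^2$.}
\end{equation}
Call a datum \emph{reduced} if $\pi_1(E)\to\pi_1(X)$ is onto and $\{\Phi<\infty\}\setminus E$ has compact closure. A reduced datum is orientable, because loops in $E$ preserve orientation.

\begin{lemma}\label{reduce}
Every $k$-datum can be replaced by a reduced one with the same $K(X)$.
\end{lemma}

\begin{proof}
Pass to the cover corresponding to the image of $\pi_1(E)$. The end $E$ lifts homeomorphically, and Definition \ref{datum} is preserved. Let $d$ be the distance from this lift. Set $\Psi=\epsilon d$ for $d\le1$, $\Psi=\big(\frac1\epsilon-\frac{d-1}{2}\big)^{-1}$ for $1\le d<1+\frac2\epsilon$, and $\Psi=\infty$ beyond. Then $2\lip\Psi-\Psi^2$ is at most $2\epsilon$ on the compact set $\{d\le1\}\setminus{\rm int}\,E$, and is nonpositive elsewhere. For small $\epsilon$ we may add $\Psi$ to $\Phi$, by \eqref{add}.
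\end{proof}

Fix a smooth convex function $\Theta$ with $\Theta(s)=0$ for $s\le-1$, $\Theta(s)=s$ for $s\ge1$, and $\Theta''>0$ on $(-1,1)$.

\begin{lemma}\label{straighten}
Suppose that Definition \ref{datum} holds except for the form of $g$ and $\psi$ on $E$. Suppose instead that $g-dt^2\oplus h'$ decays exponentially with two derivatives, that $\nabla\psi$ and $\hess\psi$ are bounded on $E$, and that for large $t$
\[
S(g,\psi)\ge c\,t^{-2}\ ,\qquad \psi\ge a\log t-C\ ,
\]
with $c>0$ and $0<a<1$. Then $g$ and $\psi$ can be changed for large $t$ to give a $k$-datum.
\end{lemma}

\begin{proof}
On $E$, condition (D3) says only that $S>0$. Cut off $g-dt^2\oplus h'$ on $[t_1,t_1+1]$. This changes $S$ by an exponentially decaying amount, so $S>0$ persists if $t_1$ is large. For $t\ge t_1+1$ the metric is now flat, and $S>0$ means that $u_1=e^{\psi/2}$ is strictly superharmonic. So is $u_2=C_1t^{a/4}$. Choose $C_1$ so that $u_2>u_1+1$ near $t=t_1+1$. For small $\tau>0$, the regularized minimum $u=u_1-\tau\Theta((u_1-u_2)/\tau)$ is positive and strictly superharmonic. It equals $u_1$ near $t=t_1+1$ and equals $u_2$ for large $t$. Replace $\psi$ by $2\log u$ for $t\ge t_1+1$.
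\end{proof}

\subsection{The descent step}

We first find a minimizing hypersurface with a cylindrical end. Because the end is smooth, the singular set will not interfere with the topology at infinity.

\begin{lemma}\label{hyper}
Let $X$ be a reduced $k$-datum with $k\ge3$ and $\rank K(X)\le2$. There are an open set $U$ containing the closure of $\{\Phi<\infty\}$, and an integral $(k-1)$-current $Z$ without boundary in $U$ which locally minimizes weighted area. For large $t$ it is the graph, with multiplicity one, of a function $f$ over $[t_1,\infty)\times T''$, where $T''\subset T'$ is a subtorus of codimension one. All derivatives of $f$ of positive order decay exponentially.
\end{lemma}

\begin{proof}
We have $\rank K(X)<k-1$. For $k\ge4$ this is the hypothesis. For $k=3$ it holds because two curves on the boundary of an oriented $3$-manifold which both bound in it have intersection number zero. Since $\pi_1(X)\cong\pi_1(E)/K(X)$, there is then a smooth map $y:X\to\R/\Z$ which on $E$ is a homomorphism $T'\to\R/\Z$ with connected kernel $T''$.

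Choose a closed smooth domain $D$, with $D\setminus E$ relatively compact, whose interior $U$ contains the closure of $\{\Phi<\infty\}$. Put $D_L=D\setminus\{t>L\}$. Let $Z^0_L$ be the part in $D_L$ of a fixed generic level set of $y$. Let $Z_L$ minimize weighted area among integral currents in $D_L$ with the same boundary as $Z_L^0$.

Let $\omega=dt\wedge\omega'$ be the parallel unit form on $E$ which calibrates the level sets of $y$. If $\phi(t)$ vanishes near $t_0$, then $\phi\,\omega$ extends by zero to an exact form on $X$, so
\begin{equation}\label{hom}
Z_L(\phi\,\omega)=Z_L^0(\phi\,\omega)\ .
\end{equation}
By approximation this holds for $\phi=e^\psi 1_{\{t>t_0\}}$. Comparing the weighted areas of $Z_L$ and $Z_L^0$, we obtain
\begin{equation}\label{excess}
\int_{D\setminus\{t>t_0\}}e^\psi\,d\|Z_L\|+\int_{\{t>t_0\}}e^\psi\big(1-\langle\omega,\vec Z_L\rangle\big)\,d\|Z_L\|\le C\ ,
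\end{equation}
with $C$ independent of $L$. By \eqref{hom} and \eqref{excess} the masses are locally bounded. A subsequence therefore converges in $U$ to a locally minimizing $Z$, which inherits \eqref{hom} and \eqref{excess}.

Consider translates of $Z$ by $t\mapsto t-\tau$, with $\tau\to\infty$. By \eqref{hom} and \eqref{excess} they subconverge, as currents and as varifolds, to a cycle in $\R\times T'$ calibrated by $\omega$. Such a cycle is a sum of level sets of $y$ with positive multiplicities, and by \eqref{hom} the total multiplicity is one. By Allard's theorem and Schauder estimates the convergence is smooth. Hence, in the Riemannian cover $T''\times\R$ of $T'$, the current $Z$ is for large $t$ the graph of a function $f$ whose derivatives of positive order tend to zero. This function obeys
\[
\dv\frac{t^a\nabla f}{\sqrt{1+|\nabla f|^2}}=0\ ,\qquad \int^\infty e(t)\,dt<\infty\ ,\quad\text{where } e(t):=\int_{\{t\}\times T''}t^a|\nabla f|^2\ .
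\]
The flux of this equation through $\{t\}\times T''$ is constant, and its square is at most $Ct^ae(t)$. Since $\int^\infty t^{-a}dt=\infty$, the flux vanishes. Multiply the equation by $f$ and integrate over $[t,t']\times T''$. In each boundary term we may subtract from $f$ its mean over the cross-section. The Poincar\'e inequality then gives $\int_t^{t'}e\le Ce(t)+Ce(t')$. Letting $t'\to\infty$ along a suitable sequence, we get $\int_t^\infty e\le Ce(t)$. Thus $\int_t^\infty e$ decays exponentially, and elliptic estimates complete the proof.
\end{proof}

\begin{lemma}\label{descent}
If $X$ is a reduced $k$-datum with $k\ge3$ and $\rank K(X)\le2$, there is a $(k-1)$-datum $X'$ with $K(X')\subset K(X)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the component of the regular part of $Z$ which contains the graph of $f$. It is two-sided, stable, and noncompact, of dimension $j=k-1$. Let $v$ be given by (F2). In this proof gradients are taken along $\Sigma$.

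Let $w\ge1$ be any smooth function on $\Sigma$, and put
\[
\psi'=\psi+\log v+\tfrac12\log w\ ,\qquad q=\nabla\log v\ ,\qquad z=\nabla\log w\ .
\]
From \eqref{gauss},
\[
S(g|_\Sigma,\psi')\ge S(g,\psi)+|q|^2-\langle q,z\rangle+\tfrac34|z|^2-\frac{\Delta_\psi w}{w}\ .
\]
Let $\cQ'$ be the expression \eqref{Q} for $\Sigma$, in dimension $k-1$, with weight $\psi'$ and the restrictions of $\chi$ and $\Phi$. Restriction does not increase $|\nabla\chi|$ or $\lip\Phi$. So for $Y$ tangent to $\Sigma$ with $|Y|\le\chi\le1$,
\begin{equation}\label{gain}
\begin{split}
\cQ'-\cQ&\ge|q|^2-\langle q,z\rangle+\tfrac34|z|^2-2\langle Y,q\rangle-\langle Y,z\rangle+|Y|^2-\frac{\Delta_\psi w}{w}\\
&=\big|q-Y-\tfrac12z\big|^2+\tfrac12|z|^2-2\langle Y,z\rangle-\frac{\Delta_\psi w}{w}\ \ge\ \tfrac12|z|^2-2|z|-\frac{\Delta_\psi w}{w}\ .
\end{split}
\end{equation}

We spend the term $\frac12|z|^2$ on a shield. Let $\mathcal S$ be the set of singular points of $Z$ in the closure of $\{\Phi<\infty\}$. It is compact. If it is empty, take $w=1$ and $\Psi=0$ below. Otherwise $j\ge7$ and $\mathcal H^{j-6}(\mathcal S)=0$. Fix $r_0>0$ less than the injectivity radius of $X$ along $\mathcal S$, and let $\mathcal U$ be the closed $r_0$-neighbourhood of $\mathcal S$. Given a small $\epsilon>0$, cover $\mathcal S$ by finitely many open balls $B(p_i,r_i)$ with $p_i\in\mathcal S$ and $\sum r_i^{j-6}<\epsilon$. Let $\rho_i$ be the distance in $X$ from $p_i$. Fix a smooth $\zeta\ge0$ equal to $1$ on $[0,r_0/2]$ and to $0$ on $[r_0,\infty)$, and define
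\[
w=1+\sum_ir_i^{j-6}G_i\ ,\qquad G_i=\zeta(\rho_i)\,\rho_i^{3-j}\ .
\]
Constants $C$ below do not depend on the cover. The mean curvature of $\Sigma$ is bounded in $\mathcal U$, so for $\rho_i\le r_0$ we have $\Delta_\Sigma\rho_i^2\ge2j-C\rho_i$. Together with $|\nabla\rho_i|\le1$, this gives
\[
\Delta_\Sigma\rho_i^{3-j}\le-(j-3)\rho_i^{1-j}(1-C\rho_i)\ .
\]
This dominates first-order terms when $\rho_i$ is small. Hence $\Delta_\psi G_i+3|\nabla G_i|\le C$, and
\begin{equation}\label{super}
\Delta_\psi w+3|\nabla w|\le C\epsilon\ .
\end{equation}

Next put
\[
\phi=\min_i\min\big\{1,(\rho_i/r_i-1)_+\big\}\ ,\qquad \Psi=\frac{w^{1/2}}{\phi}-1\in[0,\infty]\ .
\]
Then $\Psi=\infty$ on every $B(p_i,r_i)$, and outside $\mathcal U$ we have $w=1$ and $\Psi=0$. At any point, $\lip\phi$ is at most the largest $1/r_i$ for which $\rho_i\le2r_i$, and for such $i$ we have $w\ge2^{3-j}r_i^{-3}$. Therefore $\lip\phi\le\epsilon'w^{1/2}$, where $\epsilon'=C\max r_i^{1/2}$ tends to zero with $\epsilon$. If $\epsilon'\le\frac18$, then
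\[
2\lip\Psi\le(\Psi+1)|z|+2\epsilon'(\Psi+1)^2\le\Psi^2+\tfrac12|z|^2+|z|+4\epsilon'\ .
\]
Set $\Phi'=\Phi+\Psi$. By \eqref{add}, \eqref{gain}, and \eqref{super}, the expression \eqref{Q} for $(\Sigma,\psi',\chi,\Phi')$ is at least $\varsigma-C\epsilon-4\epsilon'$ in $\mathcal U$, and at least $\varsigma$ elsewhere. As $\mathcal U$ is compact, (D3) holds when $\epsilon$ is small.

The closure of $\{\Phi'<\infty\}$ in $X$ avoids the singular set of $Z$ and the boundary of $U$. It is thus the union of the end of $\Sigma$ and a compact subset of $\Sigma$. We may enlarge the metric away from this set to make $\Sigma$ complete. Condition (D2) passes to $\Pi|_\Sigma$.

It remains to check the hypotheses of Lemma \ref{straighten} on the end. There $w=1$, and the metric is exponentially close to a flat product. By \eqref{gauss}, $S(g|_\Sigma,\psi')\ge(2a-a^2)t^{-2}$. The Harnack inequality and Schauder estimates for \eqref{jacobi} bound the derivatives of $\log v$. Since $\ric=0$ and $\hess\psi\le0$ on $E$, we have $\Delta_\psi v\le0$. For $0<b<1-a$, also $\Delta_\psi t^b<0$ when $t$ is large. The minimum principle, applied to $v+\tau t^b$ with $\tau\to0$, bounds $v$ below by a positive constant. Hence $\psi'\ge a\log t-C$, and Lemma \ref{straighten} yields a datum $X'$. A loop which contracts in $\Sigma$ contracts in $X$, so $K(X')\subset K(X)$.
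\end{proof}

\subsection{Surfaces}

The next argument is the monotonicity formula of \cite[Section 2]{BH1}, applied in a conformal metric which absorbs both $\chi$ and $\Phi$.

\begin{lemma}\label{surface}
Proposition \ref{short} holds for a reduced $2$-datum.
\end{lemma}

\begin{proof}
Let $C=\{t=t_0\}$, and let $\Omega$ be the component of $\{\Phi<\infty\}\setminus{\rm int}\,E$ which contains $C$. It is relatively compact in $X$, and $\Phi$ is proper on it. Using $\varsigma$, mollification, and a partition of unity, we may replace $\Phi$ on $\Omega$ by a slightly larger smooth positive function for which $\cQ\ge0$ and $\Phi<a/t_0$ on $C$. Put
\[
\sigma=\chi+\frac{\Phi}{n-1}\ ,\qquad \tilde g=\sigma^2g\ .
\]
Taking $Y=0$ in $\cQ\ge0$ shows that $|\nabla\log(1+\Phi)|$ is bounded by a multiple of $1+\Phi$, and hence by a multiple of $\sigma$. So $(\Omega,\tilde g)$ is complete. Define $\varrho$, $\Omega_s$, and $L(s)$ as in (F3) using $\tilde g$, and let $l=\sup\varrho\in(0,\infty]$. All other quantities and integrals refer to $g$. Let $\nu$ be the unit normal of $\{\varrho=s\}$ pointing towards $C$, and set
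\[
B(s)=\int_C\partial_t\psi+\int_{\Omega_s}\big(\tfrac12R-\Delta\psi\big)\ .
\]
This function is bounded. The curve $C$ is a geodesic of $g$. So \eqref{fiala} for $\tilde g$, the divergence theorem, and the coarea formula give
\[
L'\le-B+\int_{\varrho=s}\partial_\nu(\psi-\log\sigma)\ ,\qquad B'=\int_{\varrho=s}\sigma^{-1}\big(\tfrac12R-\Delta\psi\big)\ ,\qquad L=\int_{\varrho=s}\sigma\ .
\]
If $l<\infty$, let
\[
F(s)=\tanh\frac{n(l-s)}{2}\ ,\qquad G(s)=\left(\cosh\frac{n(l-s)}{2}\right)^{2(n-1)/n}\ .
\]
If $l=\infty$, let $F=1$ and $G=e^{-(n-1)s}$. In both cases $F'=-\frac n2(1-F^2)$ and $G'=-(n-1)FG$. The function $J=G\,(B-(n-1)FL)$ therefore obeys $J'\ge G\int_{\varrho=s}\sigma^{-1}I$ in the sense of distributions, where
\[
2I=R-2\Delta\psi+n(n-1)\sigma^2+(n-1)(n-2)F^2\sigma^2-2(n-1)F\,(\sigma\,\partial_\nu\psi-\partial_\nu\sigma)\ .
\]
Insert $\cQ\ge0$ with $k=2$ and $Y=F\chi\nu$, and use $(n-1)|\partial_\nu\sigma|\le(n-1)|\nabla\chi|+|\nabla\Phi|$. Completing the square, we get
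\[
2I\ge\Big(\partial_\nu\psi-F\big((n-2)\chi+\Phi\big)\Big)^2+\frac{1-F^2}{n-1}\Phi^2+2\big(\eta+(n-1)(1-F)\big)|\nabla\chi|\ .
\]
Also $J(0)\ge G(0)\int_C(a/t_0-\Phi)>0$. Hence, for almost every $s$,
\begin{equation}\label{mono}
G(s)B(s)\ge J(s)\ge J(0)+\int_{\Omega_s}G\,\big(\eta+(n-1)(1-F)\big)|\nabla\chi|\ ,
\end{equation}
where $F$ and $G$ in the integrand are evaluated at $\varrho$.

If $l=\infty$, the left side tends to zero, which is impossible. So $\Omega$ is compact. As $s\to l$, the left side tends to $2\pi$ times the Euler characteristic of $\Omega$, by the Gauss-Bonnet theorem. Thus $\Omega$ is a disk and the limit is $2\pi$. In particular $\gamma:=\Pi_*[C]$ is a nonzero element of $K(X)$.

For a regular value $c\in(0,1)$ of $\chi$, the curves $\Omega\cap\{\chi=c\}$ are homologous to $C$ in the domain of $\Pi$. Their images in $T$ then have total length at least $|\gamma|$, so $\int_\Omega|\nabla\chi|\ge|\gamma|/\lambda$ by (D2) and the coarea formula. Finally, $2(1-F)\ge1-F^2=G^{-n/(n-1)}$, and the arithmetic-geometric mean inequality gives
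\[
G\,\big(\eta+(n-1)(1-F)\big)\ge\tfrac12\big(2\eta G+(n-1)G^{-1/(n-1)}\big)\ge\frac n2(2\eta)^{1/n}\ .
\]
So \eqref{mono} yields $\frac n2(2\eta)^{1/n}|\gamma|/\lambda\le2\pi$, which is \eqref{length}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{short}]
Apply Lemmas \ref{reduce} and \ref{descent} alternately until the dimension is two. The group $K(X)$ can only shrink. Then apply Lemmas \ref{reduce} and \ref{surface}.
\end{proof}

\subsection{From negative mass to a shielded manifold}

We now trade the hyperbolic end for a cylinder, in the spirit of Lohkamp's reduction of the positive mass theorem \cite{Lohkamp}. We carry along a conformal factor for use in Section 4.

\begin{lemma}\label{initial}
Let $(M,g)$ have a toroidal end, and let $u\in C^\infty(M)$ equal $u_0x^n+\cO(x^{n+\delta})$ there. Suppose that $e^{2u}g$ is complete, with $R\ge-n(n-1)$, and that $\partial M$ is compact with $H\le n-1$ for this metric. Suppose that $\mu^*:=\mu+2(n^2-1)u_0$ has mean value $-c<0$, and let $0<c'<c$. Then for all small $\epsilon>0$ there is an $n$-datum with $K(X)=K$, $2\eta=c'\epsilon^n$, and $\lambda=(1+o(1))\epsilon$.
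\end{lemma}

\begin{proof}
\emph{Step 1: a cylindrical end of positive scalar curvature.} Let $\zeta$ be a smooth cutoff, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Extend the end to $(-\infty,x_0]\times T$, and replace $\bar g$ by
\[
dx^2\oplus\big(h_0+\zeta(x/\epsilon^3)(h_x-h_0)\big)\ ,
\]
which we still call $\bar g$. Let $b^2$ be the first positive eigenvalue of $T$, with $b>0$, and fix $\beta>0$ with $\beta(1+2(n-1)b)<c-c'$. On the flat cylinder $(-\infty,0]\times T$, let $V_0=O(e^{bx})$ be the harmonic function with
\[
\partial_xV_0|_{x=0}=-\frac{\mu^*+c}{2(n-1)}\ .
\]
It exists because the right side has mean zero. Put $V=V_0+\beta e^{bx}$, and for $x\le2\epsilon$ define
\[
\varphi_2=\epsilon\big(1+P+\epsilon^{n-1}V(x-2\epsilon,\cdot)\big)\ ,\qquad P=\zeta(x/\epsilon^3)\,\frac{(\mu+\beta)\,x^n}{2n(n-1)}\ .
\]
Consider $\bar R+2(n-1)\bar\Delta P$. For $2\epsilon^3\le x\le2\epsilon$ it equals $(n-1)\beta x^{n-2}+O(x^{n-2+\delta})\ge0$, by \eqref{Rbar}. For $\epsilon^3\le x\le2\epsilon^3$ it is $O(\epsilon^{3(n-2)})=o(\epsilon^{n-1})$, because $\theta$ is tracefree. For $x\le\epsilon^3$ it vanishes. The remaining terms in \eqref{conf}, apart from the Laplacian of $V$, are at least quadratic in small quantities. We conclude that $\varphi_2^{-2}\bar g$ has scalar curvature at least
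\[
2(n-1)\,\epsilon^{n+1}e^{bx}\big(\beta b^2-o(1)\big)>0\ .
\]

\emph{Step 2: the layer.} In the bulk use the metric $(1-\epsilon^{n+1})^{-2}e^{2u}g$. For it, $R+n(n-1)$ is bounded below by a positive constant and $H<n-1$. On the end, for $x\ge\epsilon/2$, it equals $\varphi_1^{-2}\bar g$ with $\varphi_1=(1-\epsilon^{n+1})xe^{-u}$. On $[\epsilon/2,2\epsilon]\times T$ the difference $D=\varphi_1-\varphi_2$ increases with $x$ and vanishes along a graph $x=\epsilon+O(\epsilon^n)$. On this graph
\begin{equation}\label{jump}
\begin{split}
(n-1)\partial_xD&=n-1-\frac{\epsilon^n}{2}\Big[2(n^2-1)u_0+\mu+\beta-(\mu^*+c)+2(n-1)\beta b\Big]+o(\epsilon^n)\\
&>n-1+\tfrac12c'\epsilon^n=n-1+\eta\ .
\end{split}
\end{equation}
Fix $\epsilon$. For small $\tau>0$, join the two metrics by $\hat g=\varphi^{-2}\bar g$, where
\[
\varphi=\varphi_2+\tau\Theta(D/\tau)\ ,\qquad \chi=\Theta'(D/\tau)\ .
\]
Extend $\chi$ by $1$ over the bulk and by $0$ over the cylinder. We have
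\[
d\varphi=\chi\,d\varphi_1+(1-\chi)\,d\varphi_2\ ,\qquad \bar\Delta\varphi=\chi\bar\Delta\varphi_1+(1-\chi)\bar\Delta\varphi_2+|dD|_{\bar g}|d\chi|_{\bar g}\ .
\]
So, by \eqref{conf}, in the layer $|D|\le\tau$,
\[
R_{\hat g}+n(n-1)\chi^2-2(n-1+\eta)|d\chi|_{\hat g}=\mathcal R+2\big[(n-1)|dD|_{\bar g}-(n-1+\eta)\big]|d\chi|_{\hat g}\ .
\]
Here $\mathcal R$ is bounded uniformly in $\tau$. By continuity, there is $\tau_0>0$ such that $\mathcal R>0$ whenever $\tau<\tau_0$ and $\chi\notin[\tau_0,1-\tau_0]$. The bracket has a positive lower bound by \eqref{jump}, and where $\chi\in[\tau_0,1-\tau_0]$ the factor $|d\chi|_{\hat g}$ is at least a multiple of $1/\tau$. Thus (D3) holds for small $\tau$, with $\psi=\Phi=0$. The projection $\Pi$ to $T$ obeys (D2) with $\lambda=(1+o(1))\epsilon$.

With $t=-x/\epsilon$, the metric $\hat g$ is exponentially close to a flat product. Put $\psi=a\,\zeta(t)\log t$. For small $a>0$ we still have $S>0$ where $\chi=0$, and $S\ge a/(2t^2)$ for large $t$. Lemma \ref{straighten} then arranges (D1).

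\emph{Step 3: the boundary.} Let $d$ be the distance from $\partial M$. Choose a collar $\{d\le d_0\}$ in which $\chi=1$ and $\Delta d\le n-1$. The function $\Upsilon(d)=2n/(e^{nd}-1)$ solves $-2\Upsilon'=\Upsilon^2+2n\Upsilon$. Let $\zeta_0(d)$ be a nonincreasing cutoff, equal to $1$ for $d\le d_0/2$ and to $0$ near $d_0$. For small $d_1>0$, set
\[
p=\zeta_0(d)\Upsilon(d)\ ,\qquad \psi=-\int_d^{d_0}p\ ,\qquad \Phi=\zeta_0(d)\Upsilon(d-d_1)\ ,
\]
with $\Phi=\infty$ for $d\le d_1$. Then
\[
\cQ\ge R+n(n-1)-(2p'+2np+p^2)+(2\Phi'+2n\Phi+\Phi^2)\ .
\]
Both brackets vanish for $d_1<d\le d_0/2$, and they differ by $O(d_1)$ for $d\ge d_0/2$. So (D3) holds if $d_1$ is small. Finally, delete $\partial M$ and enlarge the metric in $\{d<d_1/2\}$ to make it complete. The resulting $X$ is diffeomorphic to the interior of $M$, so $K(X)=K$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}

The theorem is the case $u=0$ of the following statement.

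\begin{proposition}\label{mass}
Let $g$ and $u$ be as in the first two sentences of Lemma \ref{initial}, and let $\rank K\le2$. Then
\[
m+2(n^2-1)\int_Tu_0\ge-\left(\frac{4\pi}{n\ell}\right)^n|T|\ .
\]
\end{proposition}

\begin{proof}
Write the left side as $-c|T|$. We may assume that $c>0$. By Lemma \ref{initial} and Proposition \ref{short}, $K\ne0$ and $\ell\le\frac{4\pi}{n}(1+o(1))(c')^{-1/n}$. Let $\epsilon\to0$ and then $c'\to c$.
\end{proof}

\section{Variation of the metric and rigidity}

\noindent In this section $(M,g)$ obeys the hypotheses of Theorem \ref{main}(ii), equality holds in \eqref{ineq}, and $N$ is the lapse \eqref{lapse}. We regard a parallel $1$-form on $T$ as a linear function on $\Lambda$, and write $K^\perp$ for the space of those which vanish on $K$.

\subsection{Minimizers are static}

The conclusion of Lemma \ref{static} goes back to \cite{Woolgar, HJ}. We derive it from a variational inequality which also lets $h_0$ vary.

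\begin{lemma}\label{vary}
Let $\dot g$ be a symmetric tensor which vanishes near $\partial M$ and equals $\pm x^{-2}\alpha\otimes\alpha$ near infinity, where $\alpha\in K^\perp$. If $\alpha\ne0$, assume that $\theta=0$. Let $\dot m$ and $\dot R$ be the derivatives at $s=0$ of the mass and scalar curvature of $g_s=g+s\dot g$. Then
\begin{equation}\label{first}
\dot m-\int_MN\dot R\mp\tfrac12|\alpha|^2m\ \ge\ \int_MNA+2\int_{\partial M}N(n-1-H)\ .
\end{equation}
\end{lemma}

\begin{proof}
Each $g_s$ has a toroidal end, with metric $h_0\pm s\,\alpha\otimes\alpha$ at infinity, and $\dot R=\cO(x^{n+\delta})$. Since $\alpha$ vanishes on $K$, the length $\ell$ does not depend on $s$. The right side of \eqref{ineq} thus has derivative $\pm\frac12|\alpha|^2m$.

Let $\varpi>0$ be smooth and equal to $x^{n+\delta}$ near infinity, and write $B=n-1-H$. For $\epsilon>0$, solve \eqref{bvp} with
\[
2(n-1)f=-\dot R-A+\epsilon\varpi\ ,\qquad (n-1)b=-B+\epsilon\ .
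\]
For the metric $e^{2su}g_s$, the quantities $R+n(n-1)$ and $n-1-H$ equal
\[
A(1-s-2su)+s\epsilon\varpi+O(s^2\varpi)\qquad\text{and}\qquad B(1-s-su)+s\epsilon+O(s^2)\ .
\]
The first error term is uniform on the end, because $R_{g_s}+n(n-1)$ and $(n-\Delta_{g_s})u$ are $\cO(x^{n+\delta})$ together with their $s$-derivatives. Both quantities are positive for small $s>0$, so Proposition \ref{mass} applies to $g_s$ and $su$. It is an equality at $s=0$. Differentiating there gives
\[
\dot m+2(n^2-1)\int_Tu_0\ge\pm\tfrac12|\alpha|^2m\ .
\]
Insert \eqref{green} and let $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{static}
We have $\partial M=\emptyset$, $\theta=0$, and
\begin{equation}\label{stat}
N\ric=\hess N-nNg\ .
\end{equation}
Moreover, $\pi_1(\cE)\to\pi_1(M)$ is onto.
\end{lemma}

\begin{proof}
Taking $\dot g=0$ in \eqref{first} shows that $A=0$ and, since $H<n-1$, that $\partial M=\emptyset$. Taking $\dot g$ compactly supported, with either sign, gives $\int N\dot R=0$. Now
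\begin{equation}\label{adj}
N\dot R=\dv\big[N(\dv\dot g-d\tr\dot g)-\dot g(\nabla N,\cdot)+(\tr\dot g)\,dN\big]+\langle\hess N-g\Delta N-N\ric,\dot g\rangle\ ,
\end{equation}
and \eqref{stat} follows. The components of $\ric+(n-1)g$ tangent to $T$ are $O(x^{n-2})$ by \eqref{exp}; see \cite[equation (2.5)]{Woolgar}. By \eqref{II} and \eqref{lapse}, those of $N^{-1}\hess N-g$ are $-\frac12x^{n-3}\theta+O(x^{n-2})$. Hence $\theta=0$.

For the last claim we use the argument of Witten-Yau \cite{WY} and Cai-Galloway \cite{CG}. The metric $g\oplus N^2d\tau^2$ on $M\times S^1$ is complete and Einstein, with Ricci curvature $-n$. The hypersurface $\{x=\epsilon\}$ in it has mean curvature $n+O(\epsilon^n)$. Suppose that the cover of $M$ corresponding to the image of $\pi_1(\cE)$ is nontrivial. Then the preimage of $\{x=\epsilon\}$ has a compact component and at least one other. A shortest geodesic from the compact component to the union of the others has length $d\le2\log(1/\epsilon)+C$. Apply the second variation formula to parallel normal fields multiplied by $\cosh(s-d/2)$. It bounds the sum of the mean curvatures at the two endpoints by $2n\tanh(d/2)\le2n-c\epsilon^2$, with $c>0$. For small $\epsilon$ this is a contradiction, because $n\ge3$.
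\end{proof}

\subsection{Killing fields}

\begin{lemma}\label{tension}
For every $\alpha\in K^\perp$ we have $\int_T(\kappa+\mu h_0)(\alpha,\alpha)=0$.
\end{lemma}

\begin{proof}
Take $\dot g=x^{-2}\alpha\otimes\alpha$ near infinity. Applying \eqref{first} to $\dot g$ and $-\dot g$ gives $\dot m-\int N\dot R=\frac12|\alpha|^2m$. The tensor $\kappa$ does not change along $g_s$, so
\[
\dot m=\int_T\big(\tfrac12\mu|\alpha|^2-\kappa(\alpha,\alpha)\big)\ .
\]
On a level set of $x$ we have $\dot g(\nu,\cdot)=0$ and, up to errors $O(x^{n+\delta})$,
\[
(\dv\dot g)(\nu)=-\langle\dot g,\II\rangle=-\tr\dot g+\tfrac12x^n\kappa(\alpha,\alpha)\ ,\quad \partial_\nu\tr\dot g=x^n\kappa(\alpha,\alpha)\ ,\quad \frac{\partial_\nu N}{N}=1+\tfrac12\mu x^n\ .
\]
By \eqref{adj} and \eqref{stat}, $\int N\dot R=\frac12\int_T\big(\mu|\alpha|^2-\kappa(\alpha,\alpha)\big)$. Therefore $-\int_T\kappa(\alpha,\alpha)=|\alpha|^2m$, as claimed.
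\end{proof}

The identity in the next proof is a case of the Reilly formula of Li and Xia \cite{LX}. Splitting the optical metric $N^{-2}g$ is an idea of Galloway, Surya, and Woolgar \cite{GSW}, who assumed a pointwise convexity condition at infinity. Lemma \ref{tension} takes the place of that assumption.

\begin{lemma}\label{killing}
Each $\alpha\in K^\perp$ is asymptotic to a $1$-form $\hat\alpha$ on $M$ which is parallel for $N^{-2}g$. The field $\Xi=N^2\hat\alpha^\sharp$ is Killing for $g$, and $\Xi(N)=0$.
\end{lemma}

\begin{proof}
Since $\pi_1(M)=\Lambda/K$, there is a closed form $\alpha_0$ on $M$ equal to $\alpha$ near infinity. We have $N^{-1}\dv(N^2\alpha_0)=\cO(x^{n+1})$ and $\dv(N^2d\phi)=N(\Delta-n)(N\phi)$. So Lemma \ref{linear} gives $\phi=\cO(x^{n+1})$ such that $\hat\alpha=\alpha_0+d\phi$ obeys $\dv\Xi=0$. Put
\[
P=\frac{1}{2N}\mathcal L_\Xi g=N\nabla\hat\alpha+dN\otimes\hat\alpha+\hat\alpha\otimes dN\ .
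\]
This tensor is tracefree. Writing $\hat\alpha=dy$ locally, we have $P=\hess(Ny)-y\hess N$, and so $\Delta(Ny)=nNy$. Commuting derivatives and using \eqref{stat}, we find
\[
\dv P=(nNg+N\ric-\hess N)(\hat\alpha^\sharp,\cdot)=0\ .
\]
Hence $\dv\big(P(\Xi,\cdot)\big)=N|P|^2$.

On a level set of $x$, let $\Xi^\top$ be the tangential part of $\Xi$. Its coordinate components are bounded. Also $\hat\alpha(\nu)=\cO(x^{n+1})$ and $P(\nu,\nu)=O(x^n)$. Using \eqref{II} and \eqref{lapse}, we obtain
\begin{align*}
P(\Xi,\nu)&=N^{-2}\big((\partial_\nu N)\,g-N\II\big)(\Xi^\top,\Xi^\top)+O(x^n)\\
&=\tfrac12x^{n-1}(\kappa+\mu h_0)(\alpha,\alpha)+O(x^{n-1+\delta})\ .
\end{align*}
The area element is $(1+o(1))x^{1-n}dV(h_0)$. So the divergence theorem and Lemma \ref{tension} give $\int_MN|P|^2=0$, and $\Xi$ is Killing.

The function $\Xi(N)$ then solves $\Delta\,\Xi(N)=n\,\Xi(N)$. It is $O(x^{n-2})$, so it vanishes by the maximum principle. The covariant derivative of $\hat\alpha$ for $N^{-2}g$ is $N^{-1}\big(P-\langle dN,\hat\alpha\rangle g\big)$, which is therefore zero.
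\end{proof}

\subsection{Proof of Theorem \ref{main}(ii)}

\begin{proof}
Geons give equality by Section 2.2. Conversely, suppose that equality holds. Let $r=\rank K$ and $j=n-1-r$, and apply Lemma \ref{killing} to an orthonormal basis of $K^\perp$. The resulting fields $\Xi_1,\dots,\Xi_j$ are parallel for $N^{-2}g$, so they commute and are orthonormal for that metric. They are complete, being Killing fields of $g$. On the universal cover $\tilde M$, write $\hat\alpha_i=dy_i$. The flows of the $\Xi_i$ identify
\[
\tilde M=\Sigma\times\R^j\ ,\qquad g=g_\Sigma\oplus N^2|dy|^2\ ,
\]
where $\Sigma=\{y=0\}$ is complete and simply connected, has dimension $r+1$, and carries $N$ as a function.

The deck group $\Lambda/K$ acts on $y$ by a lattice of translations, with finite kernel. So $\Sigma$ finitely covers a closed subset of $M$, and $N$ is proper on $\Sigma$. The preimage of $\cE$ in $\tilde M$ is $(0,x_0]\times\R^{n-1}/K$, and there $y$ differs from an affine map by $\cO(x^{n+1})$. Thus $\Sigma$ is the interior of a compact simply connected manifold whose boundary is one $r$-torus. This is impossible for $r=0$, when the boundary would be a single point, and for $r=2$. Hence $r=1$ and $\Sigma$ is a surface.

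On $\Sigma$ we have $\ric=\frac12R_\Sigma\,g_\Sigma-(n-2)N^{-1}\hess_\Sigma N$. So \eqref{stat} shows that $\hess_\Sigma N$ is pure trace, and $\Delta N=nN$ becomes
\[
\hess_\Sigma N=\frac12\left(nN-(n-2)\frac{|\nabla N|^2}{N}\right)g_\Sigma\ .
\]
Let $o$ be a minimum point of $N$, and rescale $N$ and $y$ so that $N(o)=1$. Along a unit speed geodesic from $o$, the gradient of $N$ is tangential and $2NN''+(n-2)N'^2=nN^2$. Therefore $N=(\cosh\frac{n\rho}{2})^{2/n}$, where $\rho$ is arc length. Since $N'>0$ for $\rho>0$, these geodesics are gradient lines and $\exp_o$ is a diffeomorphism. As the Hessian is $N''g_\Sigma$, in polar coordinates
\[
g_\Sigma=d\rho^2+\left(\frac{N'(\rho)}{N''(0)}\right)^2d\vartheta^2\ ,\qquad \vartheta\in\R/2\pi\Z\ .
\]
With $\xi=2\vartheta/n$, the metric of $\tilde M$ is \eqref{geon}. Deck transformations preserve $N$, each $dy_i$, and the orientation, since they come from loops in $\cE$. They therefore act by translations of $(\xi,y)$, and they act freely. So $M$ is a geon.
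\end{proof}

\section{Conclusions}

\noindent Theorem \ref{main} makes the rigidity theorem of \cite{Woolgar} unconditional and extends it to every dimension, as long as $\rank K\le2$. It also bears on the configurations of many small horizons which were suggested in \cite{Woolgar} as possible counterexamples. Removing balls from a manifold does not change $K$, so no arrangement of such horizons on the manifold underlying a geon can have mass below $m_0$.

We have not settled Conjecture \ref{conj} in full. A counterexample would need $n\ge4$ and three independent loops at infinity which all contract in the bulk. For $n=4$ this means that $\pi_1(T)$ has finite image in $\pi_1(M)$. Such manifolds exist, for example by two surgeries along circles in a geon. In the proof of the inequality, the hypothesis on $K$ is used only at the start of Lemma \ref{hyper}. Without it there may be no hypersurface in $M$ asymptotic to a single subtorus, and we have found no substitute. We have also left aside the equality case in the presence of further ends or of a boundary on which $H$ reaches $n-1$, as well as the version of the conjecture for general initial data sets.

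\appendix
\section{Proof of Lemma \ref{linear}}

\begin{proof}
Uniqueness follows from the maximum principle, for which the boundary condition in \eqref{bvp} has the favourable sign. On the end,
\[
\Delta=(x\partial_x)^2-(n-1)x\partial_x+\tfrac12x^2(\tr_{h_x}h_x')\,\partial_x+x^2\Delta_{h_x}\ ,
\]
so $(n-\Delta)x^s=(n-s)(s+1)x^s+\cO(x^{s+n})$. Put $s'=\min\{s,n\}$. For small $x$, a large multiple of $x^s$ if $s<n$, or of $x^n-x^{n+\delta}$ if $s=n+\delta$, is a barrier for \eqref{bvp}.

Solve the problem on $M\setminus\{x<\epsilon\}$ with zero data on $\{x=\epsilon\}$. The solutions are uniformly bounded by the maximum principle, and they are $O(x^{s'})$ by the barrier. They converge along a subsequence to a solution $u$. Schauder estimates on balls of unit size give the bound $O(x^{s'})$ for all covariant derivatives of $u$.

Let $\partial$ be a parallel vector field on $T$. Then $\partial u=O(x^{s'-1})$ tends to zero. Also $(n-\Delta)\partial u=\partial f+[\partial,\Delta]u=O(x^s)$, because the commutator is $x^{n-1}$ times a second-order operator whose coefficients are bounded with respect to $g$. The same barrier gives $\partial u=O(x^{s'})$. Iterating, we obtain $u=\cO(x^{s'})$.

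If $s=n+\delta$, the equation now reads $(x\partial_x-n)(x\partial_x+1)u=\cO(x^{n+\delta})$. Integrating it in $x$ gives $u=u_0x^n+\cO(x^{n+\delta})$ with $u_0$ smooth.
\end{proof}

\end{document}
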